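\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{hq}{Herman's Question}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}
\newcommand{\id}{\operatorname{id}}

\title[Minimal energy surfaces]{Minimal energy surfaces in $\mathbb{R}^6$ and Herman's question in all dimensions}
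\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth function $H:\bR^6\to\bR$ with a compact regular level set, diffeomorphic to $\bS^5$, in which every Hamiltonian orbit is dense. The same construction works in $\bR^{2n}$ for each $n\geq 3$. Fish and Hofer proved that no such level set exists in $\bR^4$, so a question from Herman's 1998 ICM address is now answered in every dimension. In particular, neither their theorem nor Prasad's theorem on the dense existence of compact invariant sets survives the addition of a single degree of freedom. The main tool is a Hamiltonian plug that can be traded, by a $C^\infty$-small perturbation, for a new plug whose closed orbits all visit a prescribed open set.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

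Let $\Omega$ be the standard symplectic form on $\bR^{2n}$. A smooth function $H$ determines a vector field $X_H$ by $\Omega(X_H,-)=-dH$. On a compact regular level set $Y$, the orbits of $X_H$ are the leaves of the line field $\ker(\Omega|_Y)$. We call $Y$ \emph{minimal} if each leaf is dense in $Y$. The following problem was raised in \cite{Her98}.

\begin{hq}
Must a compact regular level set of a smooth function on $\bR^{2n}$, $n\geq2$, fail to be minimal?
\end{hq}

For $n=2$, Fish and Hofer \cite{FH23} showed that the answer is yes. Prasad \cite{Pra24} went further: a connected compact regular level set in $\bR^4$ has infinitely many proper compact invariant subsets, and their union is dense. Both proofs use properties of holomorphic curves that are special to dimension four, and \cite[\S1.3]{Pra24} asks whether the results extend to higher dimensions.

In any dimension, a closed orbit obstructs minimality. Closed orbits exist on contact-type level sets \cite{Vit87} and on almost every compact regular level set \cite{HZ87,Str90}. Level sets without closed orbits were constructed by Ginzburg \cite{Gin95,Gin97}, Herman \cite{Her99} and Kerman \cite{Ker02}; see \cite{Gin00} for a survey. These examples are not minimal. They are built from plugs, in the manner of Wilson \cite{Wil66}, and each plug contains a compact invariant set. We know of no published answer to Herman's question for any $n\geq3$.

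We show that the answer is negative already for $n=3$.

\begin{thm}\label{thm:main}
For every $n\geq3$, there is a smooth embedding $f:\bS^{2n-1}\to\bR^{2n}$ whose image is minimal. It can be chosen arbitrarily $C^0$-close to the inclusion of the unit sphere.
\end{thm}

An embedded sphere is a regular level set of a smooth proper function. Together with \cite{FH23}, this gives the full answer.

\begin{cor}
Let $n\geq 2$. Herman's question has a positive answer in $\bR^{2n}$ if and only if $n=2$.
\end{cor}

Rescaling the sphere into a Darboux chart, and using Liouville's theorem, gives two further consequences.

\begin{cor}
Every symplectic manifold of dimension at least $6$ contains a compact minimal hypersurface. The sphere $\bS^5$, like each higher odd-dimensional sphere, carries a smooth volume-preserving flow whose orbits are all dense.
\end{cor}

\subsection{Comments on the proof}

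\subsubsection{Conjugation and plugs}
The framework is the conjugation method of Anosov--Katok \cite{AK70}, in the Baire category form of Fathi--Herman \cite{FH77}. Katok \cite{Kat73} applied this method to ellipsoids; see \cite{FK04,LRS22} for later versions. It can push most orbits of an ellipsoid through a given open set $U$. It cannot move the $n$ closed orbits on the coordinate axes.

A plug destroys these $n$ orbits. Like all plugs since Wilson's, ours relies on cancellation between pieces that twist in opposite directions. It is a limit of hypersurfaces equivalent to the ellipsoid, in the spirit of Cieliebak's constructions \cite{Cie97}. The plug has closed orbits of its own, which fill a set $K$ that we call the \emph{trap}. The difficulty is to make these orbits visit $U$ by a small perturbation, and to end up with a plug of the same kind.

\subsubsection{Renewing the plug}
The trap has interior, and there the flow is a circle action. Any Hamiltonian on the quotient, however complicated, gives a small perturbation once it is multiplied by a small constant $\eps$. We use this freedom to remove the old plug and build a new one inside $K$.

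The key feature of our plug is that it does not fit in a flow box. One component of $K$ winds around the ellipsoid in the direction of the flow. A closed orbit of the new plug can therefore leave $K$, follow the ellipsoid flow for many turns until it reaches $U$, re-enter $K$, and undo those turns inside $K$. We call this a \emph{detour}. It changes the system only by an isomorphism, and it requires perturbations only inside $K$.

\subsubsection{Dimension six}
A detour must avoid the rest of the new plug. When $n=3$, general position cannot arrange this: the invariant tori of the plug are Lagrangian in the four-dimensional cross-sections of the flow, and the trapped orbits sweep out a hypersurface. We use a first integral instead. The new plug is tilted so that its different parts lie on different levels of this integral, and each detour takes place in one level. The part of the new plug that catches the axes is confined near a set of codimension two, which can be avoided.

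\subsection{Remarks and questions}

Lemmas \ref{lem:embed} and \ref{lem:open} show that our examples are $C^\infty$-limits of hypersurfaces isomorphic to ellipsoids. So minimal hypersurfaces occur on the boundary of the contact-type ones. This leaves the following version of the problem in \cite{Pra24} open; see \cite{CGGM23} for related results.

\begin{question*}
Let $Y\subset\bR^{2n}$, $n\geq3$, be a connected compact hypersurface of contact type. Is the union of its proper compact invariant subsets dense?
\end{question*}

We prove nothing about invariant measures. By Ginzburg--Niche \cite{GN15}, our examples carry at least two ergodic ones. We do not know whether a minimal hypersurface can carry exactly two.

\subsection{Outline of article}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:models} defines the class of plugged ellipsoids that we work with. Section \ref{sec:minimal} reduces Theorem \ref{thm:main} to a renewal statement, Proposition \ref{prop:renew}, which is proved in \S\ref{sec:renew}. Appendix \ref{sec:patterns} constructs the functions from which the plugs are made. The only background used is the Darboux and Moser theorems \cite[Chapter 3]{MS17}.

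\section{Preliminaries}\label{sec:prelim}

Fix $n\geq3$. Convergence of maps and forms means $C^\infty$-convergence.

\subsection{Leaves}

Let $\omega$ be a closed $2$-form of maximal rank on a closed $(2n-1)$-manifold $Y$. Its \emph{leaves} are the integral curves of $\ker\omega$. A hypersurface $Y\subset\bR^{2n}$ carries the form $\omega_Y:=\Omega|_Y$. An \emph{isomorphism} is a diffeomorphism preserving the $2$-forms.

For an open set $U\subseteq Y$, let $\cO(U)$ be the union of the leaves that meet $U$. We often use the following consequence of continuous dependence for ODEs: if a compact set lies in $\cO(U)$, then it still does after a small perturbation of $\omega$.

\begin{lem}\label{lem:embed}
Let $f:\bS^{2n-1}\to\bR^{2n}$ be an embedding and let $\omega_i\to f^*\Omega$ be closed $2$-forms. For large $i$, there are embeddings $f_i\to f$ with $f_i^*\Omega=\omega_i$.
\end{lem}

\begin{proof}
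By Hodge theory, $\omega_i-f^*\Omega$ has primitives tending to $0$. Extend them to $1$-forms $\alpha_i\to0$ supported in a fixed compact subset of $\bR^{2n}$. Moser's argument gives diffeomorphisms $\psi_i\to\id$ with $\psi_i^*\Omega=\Omega+d\alpha_i$. Set $f_i:=\psi_i\circ f$.
\end{proof}

\subsection{Moving isotropic cells}

A \emph{cell} is a smoothly embedded closed ball or cube, possibly a point.

\begin{lem}\label{lem:cells}
Let $V$ be a non-empty open subset of a connected symplectic manifold. Any finite collection of disjoint isotropic cells can be moved into $V$ by a compactly supported Hamiltonian isotopy.
\end{lem}

\begin{proof}
Compactly supported Hamiltonian isotopies act transitively on tuples of distinct points. So one of them moves a neighborhood of the center of each cell into $V$. It remains to shrink each cell towards its center. If $v$ is the contracting vector field on a cell, then $\iota_v\omega$ vanishes on the tangent spaces of the cell. Hence it agrees along the cell with the differential of a function supported nearby. Thus $v$ extends to a Hamiltonian vector field supported near the cell.
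\end{proof}

\subsection{Ellipsoids}\label{subsec:ellipsoids}

Identify $\bR^{2n}$ with $\bC^n$ and put $\mu_i:=\pi|z_i|^2$. For $w\in(0,\infty)^n$, let $E_w:=\{\sum w_i\mu_i=1\}$. A \emph{torus} in $E_w$ is an orbit of the standard $\bT^n$-action. The \emph{axes} are the $n$ tori on which only one coordinate is nonzero.

Call $w$ \emph{irrational} if its entries are rationally independent. Then each leaf of $E_w$ is dense in its torus. Call $w$ \emph{periodic} if it is proportional to a vector of pairwise coprime integers. Then the leaves are the orbits of a circle action that is free away from the axes. Both kinds of $w$ are dense; for the second, use vectors of distinct primes.

For periodic $w$, let $M_w$ be the space of free orbits. It is a symplectic manifold of dimension $2n-2$. A compactly supported function on $M_w$ lifts to a circle-invariant function on $\bC^n$, supported as close as we like to the preimage of its support in $E_w$. In this way, compactly supported Hamiltonian isotopies of $M_w$ lift to Hamiltonian isotopies of $\bC^n$ that preserve $E_w$.

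\subsection{Charts and shears}

A \emph{chart} for $E_w$ is a system of coordinates $(h,y,p,\theta,\phi,t)$ on $(\bC^*)^n$, where $y=(y_1,y')\in\bR\times\bR^{n-3}$, such that:
\begin{itemize}
\item $(h,y,p)$ is an affine function of $\mu$;
\item $(\theta,\phi,t)$ is a group isomorphism from the torus of arguments to a product of circles $\bR/m_0\bZ\times\prod_{i=1}^{n-2}\bR/m_i\bZ\times\bR/\bZ$, for some real numbers $m_i>0$;
\item $\Omega=dh\wedge d\theta+dy\wedge d\phi+dp\wedge dt$;
\item $E_w$ is given by an equation $p=\ell(h,y)$, where $\ell=\nu_0h+\nu\cdot y+\mathrm{const}$.
\end{itemize}
We use $e:=p-\ell(h,y)$ in place of $p$. Set
\[
\vartheta:=d\theta+\nu_0\,dt,\qquad \varpi:=d\phi+\nu\,dt,\qquad \sigma:=dy\wedge\varpi.
\]
Then $\Omega=dh\wedge\vartheta+\sigma+de\wedge dt$. The leaves of $\{e=0\}$ are the curves on which $dh$, $dy$, $\vartheta$ and $\varpi$ vanish.

Suppose that $f(h,y,t)$ has zero mean in $t$, and put $A:=\int_{-1/2}^t f$. The \emph{shear by $f$} is the map that fixes $(h,y,t)$ and sends
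\begin{equation}\label{eq:shear}
(\theta,\phi,e)\mapsto(\theta-\partial_hA,\ \phi-\partial_yA,\ e+f).
\end{equation}
It preserves $\Omega$, because it changes $\Omega$ by $d(dA)=0$.

\section{Plugged ellipsoids}\label{sec:models}

\subsection{Skeleta and patterns}

Fix $y_-<-3$ and $y_+>3$. The \emph{skeleton} with ends $y_\pm$ consists of the following three disjoint connected graphs in the $(y_1,t)$-annulus $\bR\times\bR/\bZ$:
\begin{align*}
C_0&:=\big([y_-,y_+]\times\{0\}\big)\cup\{(\sin 2\pi t,\,t):t\in\bR/\bZ\},\\
C_1&:=\big([y_-,\tfrac12]\times\{\tfrac14\}\big)\cup\big(\{-2\}\times[\tfrac14,\tfrac78]\big)\cup\big([-2,-\tfrac9{10}]\times\{\tfrac78\}\big),\\
C_2&:=\big([-\tfrac12,y_+]\times\{-\tfrac14\}\big)\cup\big(\{2\}\times[-\tfrac78,-\tfrac14]\big)\cup\big([\tfrac9{10},2]\times\{-\tfrac78\}\big).
\end{align*}
The first segment listed in $C_i$ is its \emph{arm}. We regard $C_i$ as a subset of $(y,t)$-space by setting $y'=0$. Three features will be used.
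\begin{itemize}
\item Each $t$-circle over $[y_-,y_+]$ meets the arm of $C_0$, and also the arm of $C_1$ or of $C_2$.
\item The sine curve in $C_0$ winds once around the annulus.
\item $C_1$ hooks around $C_0$: the segment $\{-\frac9{10}\}\times[\frac14,\frac78]$ has both ends on $C_1$ and crosses $C_0$. The same holds for $C_2$ after applying $(y_1,t)\mapsto(-y_1,-t)$.
\end{itemize}

A \emph{pattern} is a pair of smooth functions $a(y,t)\in\bR$ and $b(y,t)\in[0,1]$ such that:
\begin{enumerate}[(i)]
\item $a$ and $1-b$ have compact support, and $a\neq0$ wherever $b=0$;
\item $b=0$ near the skeleton, $a>0$ on $C_0$, and $a<0$ on $C_1\cup C_2$;
\item $\int a(y,t)F(b(y,t))\,dt=0$ for every $y$ and every continuous function $F$;
\item every derivative of $b$ is $O(b^{1-\rho})$ for every $\rho\in(0,1)$.
\end{enumerate}
The next lemma is proved in Appendix \ref{sec:patterns}.

\begin{lem}\label{lem:pattern}
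Let $O^+$ and $O^-$ be disjoint open neighborhoods of $C_0$ and $C_1\cup C_2$. There is a pattern such that $a$ and $1-b$ are supported in $O^+\cup O^-$ and $\pm a\geq0$ on $O^\pm$.
\end{lem}

\subsection{Plugs}

Fix smooth functions $S_0,S_1:\bR\to\bR$ as follows. We have $S_0=0$ on $[-1,1]$, $S_0'>0$ elsewhere, and $S_0(r)=r$ for $|r|\geq2$. The function $S_1$ is supported in $(-4,4)$, and $S_1(r)=r$ for $|r|\leq3$.

Choose a pattern, constants $\delta,\lambda>0$, and a smooth function $\chi(h)$ equal to $1$ near $0$. The associated \emph{plug} $P$ is the hypersurface parameterized by $(r,y,\theta,\phi,t)$ through
\begin{equation}\label{eq:plug}
h=\fh:=br+(1-b)\,\delta S_0(r/\delta),\qquad e=\fe:=\lambda a\,\delta S_1(r/\delta)\,\chi(\fh).
\end{equation}
We have $\partial_r\fh\geq0$, with equality exactly where $b=0$ and $|r|\leq\delta$. At such points $\partial_r\fe=\lambda a\neq0$. So $P$ is smoothly embedded. These points form the \emph{trap}
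\[
K:=\{h=0,\ b=0,\ |e|\leq\lambda\delta|a|\}.
\]
The $\theta$-circles in $K$ are called \emph{trap circles}. Let $Y_K$ be the projection of $\{b=0\}$ to $y$-space.

Let $D_i$ be the component of $\Int\{b=0\}$ that contains $C_i$. The three \emph{chambers} are
\[
K_i:=\{h=0,\ (y,t)\in D_i,\ |e|<\lambda\delta|a|\},\qquad i=0,1,2.
\]
Each is open in $P$. We have $K_i=\bS^1\times B_i$, where $\bS^1$ is the $\theta$-circle and $B_i$ is connected. The form $\omega_P$ on $K_i$ is pulled back from the symplectic form $\sigma+de\wedge dt$ on $B_i$.

\subsection{Models}

A \emph{box} is a subset of a chart of the form
\[
Q=\{|h|\leq h_0,\ |e|\leq e_0,\ y\in Y_0\}\cap\big(\{|y_1|\leq3\}\cup\{|t|\leq\tfrac13\}\big),
\]
where $Y_0$ is compact. Its central part $Q_0:=Q\cap\{|y_1|\leq3\}$ is $\bT^n$-invariant. A \emph{segment} is a leaf arc of $\{e=0\}$ running from $t=-\frac13$ to $t=\frac13$.

Suppose we are given $w$, a chart, a box $Q$, and a plug $P$ such that $P\setminus\{e=0\}$ has closure in $\Int Q$. Let $j$ be a symplectic embedding of a neighborhood of $Q$ into $\bC^n$ such that:
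\begin{enumerate}[(M1)]
\item $j^{-1}(E_w)=\{e=0\}$;
\item $j=\id$ near $Q_0$;
\item each axis contains the image of a point, called an \emph{axis point}, with $h=e=t=0$, $y'=0$ and $y_-<y_1<-3$.
\end{enumerate}
The hypersurface
\[
Z:=(E_w\setminus j(Q))\cup j(P\cap Q),
\]
together with these data, is called a \emph{model}. It is an embedded sphere. We regard $K$ and the $K_i$ as subsets of $Z$. Set $\cT:=Q\cap\{h=0,\ y\in Y_K\}$.

\begin{lem}\label{lem:dynamics}
Every model has the following properties.
\begin{enumerate}[(a)]
\item The trap circles are leaves. The closure of any leaf that meets $j(\cT)$ contains a trap circle.
\item There is an isomorphism $E_w\setminus j(\cT)\to Z\setminus j(\cT)$. It is the identity outside a compact subset of $j(\Int Q)$, and it preserves the coordinates $(h,y)$ on $j(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $d\fh=0$ on $K$, so $\partial_\theta$ spans $\ker\omega_P$ there. The functions $h$ and $y$ are constant on leaves of $P$, since $P$ is invariant under translations in $(\theta,\phi)$. Away from $K$, the plug is a graph $e=f(h,y,t)$, so $t$ is strictly monotone on leaves. Follow a leaf in $\cT\setminus K$ towards an adjacent zero of $b(y,-)$, in a direction that keeps it in $Q$. It accumulates on $K$. This proves (a).

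For fixed $(h,y)\notin\{0\}\times Y_K$, the function $f$ has the form $aF(b)$. It has zero mean by (iii). The shear by $f$ proves (b). It has the required support because $a$ vanishes for $|t|\geq\frac13$ when $|y_1|$ is close to or larger than $3$.
\end{proof}

\subsection{Three operations on models}

\subsubsection{Narrowing}\label{subsubsec:narrow}
Multiply $\chi$ by a cutoff equal to $1$ near $h=0$, and multiply $a$ by a cutoff in $y$ equal to $1$ near $Y_K$. This changes $f$ by a smooth function of zero mean. The shear by that function is an isomorphism from $Z$ to the new model. It is supported in $j(Q)$, fixes $K$, and preserves $(h,y)$. We may therefore shrink $Q$ so that it lies over any given neighborhood of $\{0\}\times Y_K$ in $(h,y)$-space.

\subsubsection{Conjugation}\label{subsubsec:conj}
Suppose that $w$ is periodic. Let $M_w^\circ\subset M_w$ be the set of leaves disjoint from $Q_0$. It is connected. Indeed, its quotient by $\bT^n$ is a simplex of dimension $n-1\geq2$, minus possibly its vertices, minus an interior set of the form $[-h_0,h_0]\times Y$ with $Y$ compact. By \S\ref{subsec:ellipsoids}, the end of any compactly supported Hamiltonian isotopy of $M_w^\circ$ lifts to a symplectomorphism $\psi$ of $\bC^n$ that preserves $E_w$ and is the identity near $Q_0$. Then $\psi(Z)$ is a model, with embedding $\psi\circ j$.

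\subsubsection{Changing the weights}

\begin{lem}\label{lem:weights}
For $w'$ close to $w$, there are models $Z_{w'}$ with the same box, plug and axis points as $Z$, whose embeddings $j_{w'}$ tend to $j$ as $w'\to w$. If $j=\id$ near a compact union of segments in $\{y_1\geq-3\}$, then $j_{w'}=\id$ on a fixed neighborhood of that union.
\end{lem}

\begin{proof}
Keep the coordinates $(h,y,p,\theta,\phi,t)$, and write $z=(h,y,\theta,\phi)$. The ellipsoid $E_{w'}$ is given by $p=\ell'(h,y)$. The set $j^{-1}(E_{w'})$ is a graph $p=\ell''(z,t)$. Both functions tend to $\ell$, and they agree where $j=\id$. Let $R'_t$ and $R''_t$ be the holonomies of the leaves of these two graphs from time $0$ to time $t$. Near $Q\cap\{|t|\leq\frac13\}$, define
\[
(z,t,p)\mapsto\big(\bar z,\ t,\ p-\ell'(z)+\ell''(\bar z,t)\big),\qquad \bar z:=R_t''(R_t')^{-1}(z).
\]
This map is symplectic, tends to the identity, and takes the first graph to the second. It is the identity near any segment near which $j=\id$. In particular, it extends by the identity near $Q_0$. Precomposing $j$ with it gives (M1) and (M2).

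The axes now cross $\{t=0\}$ close to the old axis points. To restore (M3), precompose with a small Hamiltonian diffeomorphism of $z$-space supported near those points. Extend it to be independent of $e$ and to commute with the holonomy $R'_t$.
\end{proof}

\subsubsection{Existence of models}\label{subsubsec:exist}
Let $E_w$ be the unit sphere, so that $M_w=\mathbb{CP}^{n-1}$ contains the axes. Choose a chart, scaling $y_1$ so that $[-5,5]$ lies in its range when $h=e=0$ and $y'=0$. Take $y_\pm=\pm4$ and a thin box. Pick $n$ points as in (M3) that lie on distinct leaves. As in \S\ref{subsubsec:conj}, choose $j$ to move these leaves to the axes and to fix a neighborhood of $Q_0$. Insert a plug given by Lemma \ref{lem:pattern}. As $\delta\to0$, the resulting models converge in $C^0$ to the unit sphere.

\section{Existence of minimal energy surfaces}\label{sec:minimal}

\subsection{An approximation result}

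A \emph{pair} $(Z,U)$ is a model $Z$ with a non-empty open subset $U$. We say that it is \emph{approximated by pairs} with some property if there are models $Z_i$ and diffeomorphisms $F_i:Z\to Z_i$ such that $F_i^*\omega_{Z_i}\to\omega_Z$ and each $(Z_i,F_i(U))$ has the property. Approximations can be composed. Each of the three operations above gives one.

\begin{prop}\label{prop:main}
Every pair is approximated by pairs $(Z',U')$ in which every leaf meets $U'$.
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $\cS$ be the set of embeddings $\bS^{2n-1}\to\bR^{2n}$ whose image is isomorphic to a model. Its closure $\overline\cS$ in the space of smooth embeddings is a Baire space. For a non-empty open set $U\subseteq\bS^{2n-1}$, consider the set of $f\in\overline\cS$ such that every leaf of $f^*\Omega$ meets $U$. It is open. It is dense by Proposition \ref{prop:main} and Lemma \ref{lem:embed}. Letting $U$ range over a countable basis, we find that a dense set of $f\in\overline\cS$ have minimal image. By \S\ref{subsubsec:exist}, $\cS$ contains embeddings arbitrarily $C^0$-close to the inclusion.
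\end{proof}

\subsection{Main technical proposition}

A \emph{guide} for a model is a finite graph $G$ in $(y,\phi)$-space of the following kind. It consists of a connected graph in $\{y_-<y_1<-3,\ y'=0\}$ that contains the projections of the axis points, together with an edge parallel to the $y_1$-axis that joins it to $\{y_1=-3\}$. Let $\widehat G$ be the union of the segments through $\{h=t=0,\ (y,\phi)\in G\}$.

A pair $(Z,U)$ is \emph{prepared} if $w$ is irrational and there are a guide $G$ and a number $y_*\in(3,y_+)$ such that:
\begin{enumerate}[(P1)]
\item $j=\id$ near the segments through $\{h=t=0,\ \phi=0,\ y'=0,\ 3\leq y_1\leq y_*\}$;
\item $j(\widehat G)$ is disjoint from $\cA:=\{h=e=0,\ y'=0,\ -\frac{14}5\leq y_1\leq y_*\}$;
\item the torus $\{h=e=0,\ y=(y_*,0)\}$ meets $U\setminus j(Q)$.
\end{enumerate}
Here $\cA$ and the torus in (P3) are subsets of $E_w$ described in the chart itself, not through $j$.

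\begin{prop}\label{prop:renew}
Let $(Z,U)$ be a pair. Each of the following can be achieved, separately, by pairs $(Z',U')$ that approximate it.
\begin{enumerate}[(a)]
\item $U'$ is not contained in the trap $K'$.
\item If $(Z,U)$ is prepared, then the chamber $K_0'$ meets $U'$.
\item If $K_0$ meets $U$ and $i\in\{1,2\}$ is given, then $K_i'$ meets $U'$. Moreover, $K'_l$ meets $U'$ for each $l$ such that $K_l$ meets $U$.
\item If all three chambers meet $U$, then every trap circle of $Z'$ meets $U'$.
\end{enumerate}
\end{prop}

The proof occupies \S\ref{sec:renew}.

\subsection{Proof of Proposition \ref{prop:main}}

\begin{proof}
We replace $(Z,U)$ by approximating pairs several times, without changing notation. There are $4$ steps.

\noindent\textbf{Step 1:} We make the pair prepared. By Proposition \ref{prop:renew}(a), assume $U\not\subseteq K$. The set $(P\cap\{h=0\})\setminus K$ is nowhere dense in $P$. After narrowing, we may therefore assume that $U\setminus j(Q)$ is non-empty. By Lemma \ref{lem:weights}, assume also that $w$ is periodic.

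Choose a guide $G$. Choose $y_*>3$ so close to $3$ that $j$ is defined and equal to the identity near $\cA$. Then (P1) holds, and (P2) holds because $j$ is injective.

Remove from $M_w^\circ$ the leaves that meet $j(\widehat G)$ or the segments in (P1). They form a closed subset covered by finitely many smooth images of surfaces. Since $\dim M_w\geq4$, what remains is connected, open and dense. It contains a leaf that meets $U\setminus j(Q)$. It also contains a leaf of the torus in (P3), since the leaves of that torus form an $(n-1)$-dimensional family from which we have removed a circle. Move the first leaf to the second by an isotopy supported in what remains, and conjugate $Z$ accordingly. This gives (P3) and preserves (P1) and (P2). All three conditions persist when we use Lemma \ref{lem:weights} to make $w$ irrational.

\noindent\textbf{Step 2:} Apply Proposition \ref{prop:renew}(b), then (c) for $i=1$ and $i=2$, and then (d). Now every trap circle meets $U$. This persists under a small change of weights, so assume again that $w$ is periodic. Write $\cO:=\cO(U)\subseteq Z$.

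By Lemma \ref{lem:dynamics}(a), $Z\cap j(\cT)\subset\cO$. Hence there is a compact neighborhood $V$ of $\{(0,y):y\in Y_K,\ |y_1|\leq3\}$ such that $j=\id$ near $Q_V:=\{(h,y)\in V,\ |e|\leq e_0\}$ and
\begin{equation}\label{eq:QV}
Z\cap Q_V\subset\cO.
\end{equation}
After narrowing, which preserves \eqref{eq:QV}, assume that $Q_0$ lies over $\Int V$.

\noindent\textbf{Step 3:} Call a leaf of $E_w$ \emph{good} if it meets $\cO\setminus j(Q)$. This is an open condition. We arrange that every torus not lying over $\Int V$ contains a good leaf.

The leaves over $V$ that avoid $Q_0$ are good by \eqref{eq:QV}. Each axis is good, since it enters $j(\cT)$ from outside $j(Q)$ by (M3). So all leaves in some $\bT^n$-invariant open neighborhood $W$ of the axes are good.

The real ellipsoid $\Lambda:=E_w\cap\bR^n$ is isotropic, is nowhere tangent to the leaves, and meets every torus. Choose finitely many small closed balls in $\Lambda$, disjoint from $Q_0$ and from the axes, which together meet every torus that is neither in $W$ nor over $\Int V$. They project to isotropic cells in $M_w^\circ$.

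Rotate each ball by a generic element of $\bT^n$. The cells then become disjoint from each other and from the image of $\Lambda$. To see this, take the $w_i$ to be integers. If a leaf other than an axis meets both $\Lambda$ and its rotation by angles $(\alpha_1,\dots,\alpha_n)$, then $w_l\alpha_i-w_i\alpha_l\in\pi\bZ$ for some $i\neq l$.

The image of $\Lambda$ has codimension $n-1\geq2$, so its complement in $M_w^\circ$ is connected. Apply Lemma \ref{lem:cells} in this complement to move the cells into the set of good leaves, and conjugate $Z$ by the inverse map. Now every leaf in the cells is good. The leaves through $\Lambda\cap W$ have not moved and are still good. This completes the step.

\noindent\textbf{Step 4:} By compactness, the conclusions of Steps 2 and 3 persist when we use Lemma \ref{lem:weights} to make $w$ irrational. We claim that every leaf $\gamma$ of $Z$ now meets $U$.

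If $\gamma$ meets $j(\cT)$, use Lemma \ref{lem:dynamics}(a). Otherwise, Lemma \ref{lem:dynamics}(b) identifies $\gamma$ with a leaf of $E_w$, which is dense in its torus. If that torus lies over $\Int V$, then $\gamma$ meets $Q_V$ and we use \eqref{eq:QV}. If not, then by Step 3 the leaf meets the open set $\cO\setminus j(Q)$. The identification is the identity there, so $\gamma\subset\cO$.
\end{proof}

\section{Renewing the plug}\label{sec:renew}

We now prove Proposition \ref{prop:renew}. Fix a pair $(Z,U)$ and a guide $G$. If the pair is prepared, use the guide from (P2).

\subsection{Opening the old plug}

A \emph{clock} is a smooth function $k(y,t)$ such that:
\begin{itemize}
\item $k$ is compactly supported in $D_0\cup D_1\cup D_2$, $ak\geq0$, and $k\neq0$ on the skeleton;
\item $k$ has zero mean in $t$;
\item $k$ is independent of $y$ for $y$ near $[y_-,-3]\times\{0\}$.
\end{itemize}
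Clocks exist. Take bump functions $k_+\geq0$ around $C_0$ and $k_-\geq0$ around $C_1\cup C_2$ that satisfy the last condition, and put $k:=k_+\int k_-\,dt-k_-\int k_+\,dt$. Fix a clock and set $\kappa:=\int_{-1/2}^tk$.

\begin{lem}\label{lem:open}
There is a constant $\eta_*>0$, with $\eta_*|k|<\lambda\delta|a|$ on $\supp k$, such that the following holds. For all small $\eps>0$ there is a smooth function $f_\eps(h,y,t)$ of zero mean in $t$, whose graph agrees with $\{e=0\}$ outside a compact subset of $\Int Q$, with these properties.
\begin{enumerate}[(a)]
\item Let $Z_\eps$ be obtained from $Z$ by replacing $P$ with the graph $e=f_\eps$. There are diffeomorphisms $\Pi_\eps:Z\to Z_\eps$ that tend to the inclusion of $Z$. They are the identity outside $j(Q)$, and on the chambers they change only the coordinate $h$.
\item For $|\eta|\leq\eta_*$ we have $f_\eps(\eps\eta,y,t)=\eta\,k_\eps(y,t)$, where $k_\eps\to k$.
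\end{enumerate}
\end{lem}

\begin{proof}
There are $2$ steps.

\noindent\textbf{Step 1:} For small $s>0$, replace $b$ by $b_s:=b+s(1-b)$ in \eqref{eq:plug}. The parameterizations converge to that of $P$ as $s\to0$. Each new hypersurface is a graph, and its graphing function has zero mean by (iii).

Since $b_s\geq\max(b,s)$, property (iv) shows that each derivative of $s/b_s$ is $O(s^{-\rho})$ for every $\rho>0$. Set $R:=s^{-\rho(s)}$, where $\rho(s)>0$ is continuous and tends to $0$ slowly enough. Then
\begin{equation}\label{eq:R}
R\to\infty,\qquad R^{-1}s/b_s\to0\ \text{ in }C^\infty,\qquad sR^l\to0\ \text{ for every }l.
\end{equation}
The quantity $\eps:=s/R$ takes all small positive values, so we may regard $s$ as a function of $\eps$.

\noindent\textbf{Step 2:} Fix a bounded non-decreasing function $S_2$ that is the identity on $[-1,1]$ and is locally constant outside $[-2,2]$. Fix a cutoff $\chi_0\geq0$ supported in $(-1,1)$ and equal to $1$ near $0$. Define $f_\eps$ by adding
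\[
k(y,t)\,\eta_*S_2\big(h/(\eta_*\eps)\big)\,\chi_0\big(h/(s\delta)\big)
\]
to the graphing function from Step 1. The mean is still zero.

The change takes place over a compact subset of the chambers. There the hypersurface is now given by
\[
h=sr,\qquad e=\lambda ar+k\,\eta_*S_2(Rr/\eta_*)\chi_0(r/\delta),\qquad |r|<\delta.
\]
Since $ak\geq0$, we have $|\partial_re|\geq\lambda|a|/2$ if $\eta_*$ is small, independently of $\eps$. So $r$ is a function of $(e,y,t)$ whose derivatives are bounded by powers of $R$. By \eqref{eq:R}, $h=sr$ tends to $0$ as a function of $(e,y,t)$. Define $\Pi_\eps$ by keeping $e$ fixed on the chambers, and by keeping $r$ fixed elsewhere. These prescriptions agree away from the change. This proves (a).

Let $h=\eps\eta$ with $|\eta|\leq\eta_*$. In Step 1, the corresponding value of $r$ is $h/b_s=O(R^{-1})$. Hence all the cutoffs are inactive, and (b) holds with $k_\eps=k+\lambda aR^{-1}s/b_s$.
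\end{proof}

\subsection{Admissible perturbations}

Let $N$ be the set of $(\eta,y,\phi,t)$ such that $|\eta|<\eta_*$ and $(y,t)$ lies in the projection of $\Int Q$. Using $j$ and the substitution $h=\eps\eta$, we regard $\bS^1\times N$ as an open subset of $E_w$. On this subset, $\omega_{E_w}=\eps\,d\eta\wedge\vartheta+\sigma$.

Let $N_k:=N\cap\{k\neq0\}$. For a $2$-form $\sigma'$ on $N$, write
\[
\widehat\sigma':=\sigma'+d\eta\wedge d\kappa.
\]
The map
\[
\Psi(\eta,y,\phi,t):=(y,\ \phi-\eta\,\partial_y\kappa,\ t,\ e=\eta k)
\]
is an open embedding of $N_k$ into $B_0\cup B_1\cup B_2$. It pulls $\sigma+de\wedge dt$ back to $\widehat\sigma$. In particular, $\widehat\sigma$ is symplectic on $N_k$.

Call $\sigma'$ \emph{admissible} if $\sigma'=\sigma+d\alpha_1$, where $\{\alpha_u\}_{u\in[0,1]}$ is a piecewise smooth path of $1$-forms supported in a compact subset of $N_k$, such that $\alpha_0=0$ and each $\widehat\sigma+d\alpha_u$ is symplectic on $N_k$. Moser's argument then gives a diffeomorphism $\Phi$ of $N_k$ with $\Phi^*\widehat\sigma=\widehat\sigma'$. It is the end of an isotopy supported in the same compact set. It commutes with any circle action that preserves $\widehat\sigma$ and the $\alpha_u$.

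Define a closed $2$-form on $E_w$ by
\[
\omega_\eps[\sigma']:=\omega_{E_w}+(\sigma'-\sigma).
\]
This is a large perturbation of the ellipsoid. The next lemma says that it is a small perturbation of $Z$.

\begin{lem}\label{lem:realize}
Let $\sigma'$ be admissible, and let $\Delta$ be a compactly supported symplectomorphism of $B_0\cup B_1\cup B_2$. There are diffeomorphisms $F_\eps:Z\to E_w$, equal to the identity outside $j(Q)$, such that $F_\eps^*\omega_\eps[\sigma']\to\omega_Z$ as $\eps\to0$. For $x\in N_k$, the set $F_\eps^{-1}(\bS^1\times\{x\})$ is the trap circle over a point that tends to $\Delta\Psi\Phi(x)$, locally uniformly in $x$.
\end{lem}

\begin{proof}
The map $\id\times\Delta$ extends to an automorphism of $(Z,\omega_Z)$, so we may assume $\Delta=\id$. Let $\Theta_\eps:E_w\to Z_\eps$ be the isomorphism given by the shear by $f_\eps$. Put $\kappa_\eps:=\int_{-1/2}^tk_\eps$, and use $\theta_\eps:=\theta-\kappa_\eps/\eps$ in place of $\theta$ as a coordinate on $\bS^1\times N$.

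By \eqref{eq:shear} and Lemma \ref{lem:open}, in these coordinates $\Pi_\eps^{-1}\Theta_\eps$ preserves the angle and converges to $\id\times\Psi$ on compact subsets of $\bS^1\times N_k$. Moreover,
\[
\omega_\eps[\sigma']=\eps\,d\eta\wedge(d\theta_\eps+\nu_0\,dt)+\sigma'+d\eta\wedge d\kappa_\eps\ \longrightarrow\ \widehat\sigma',
\]
and likewise $\omega_{E_w}\to\widehat\sigma$. Let $\Phi_\eps$ be the diffeomorphism of $E_w$ given by $\id\times\Phi$ in these coordinates. Then $(\Phi_\eps)_*\omega_\eps[\sigma']-\omega_{E_w}$ is supported in a fixed compact subset of $\bS^1\times N_k$ and tends to $0$. Since $(\Theta_\eps^{-1}\Pi_\eps)^*\omega_{E_w}=\Pi_\eps^*\omega_{Z_\eps}\to\omega_Z$, we can take $F_\eps:=\Phi_\eps^{-1}\Theta_\eps^{-1}\Pi_\eps$.
\end{proof}

\subsection{The new plug}\label{subsec:newplug}

\subsubsection{Catching the axes}
Choose $\tilde y_-<y_\Gamma<-3$ and $\tilde y_+>3$ very close to $\mp3$. We require that $[\tilde y_-,\tilde y_+]\subset(y_-,y_+)$ and that $j=\id$ near $\{h=e=0,\ y'=0,\ \tilde y_-\leq y_1\leq\tilde y_+\}$. Let $\widetilde C_i\subset C_i$ be the skeleton with ends $\tilde y_\pm$.

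The graph $G\cap\{y_1\leq y_\Gamma\}$ is connected. Choose a Hamiltonian diffeomorphism $g$ of $(y,\phi)$-space, supported very close to this graph, such that $g^{-1}$ takes the projections of the axis points into $\{y=(y_\Gamma,0)\}$. Let $g$ act on $Q$ and on $N$ through the coordinates $(y,\phi+\nu t)$, fixing the other coordinates. This makes sense because $|t|\leq\frac13$ wherever $y_1<-3$. The map $g$ preserves $\sigma$, $k$ and $\kappa$. In the prepared case, we use (P2) to take the support so small that
\begin{equation}\label{eq:avoid}
j\big(\supp g\cap\{h=e=0\}\big)\cap\cA=\emptyset.
\end{equation}

Define a compact, nowhere dense subset of $N_k$ by
\[
X:=g\big(\{\eta=0,\ (y,t)\in\widetilde C_0\cup\widetilde C_1\cup\widetilde C_2\}\big).
\]
Call the image under $g$ of a $\phi_1$-circle a \emph{$g$-circle}.

\subsubsection{Tilting}
For a large constant $c$, set
\begin{equation}\label{eq:tilt}
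\tilde y_1:=y_\Gamma+c\eta,\qquad \tilde h:=\tilde y_1-y_1,\qquad \tilde\theta:=-\phi_1,\qquad \tilde\phi_1:=\phi_1+\eps\theta/c,
\end{equation}
where $\eta=h/\eps$. Keep the remaining coordinates. We have
\[
d\tilde h\wedge d\tilde\theta+d\tilde y_1\wedge d\tilde\phi_1=dh\wedge d\theta+dy_1\wedge d\phi_1.
\]
From now on, $\eps\to0$ through values for which $cm_1/(\eps m_0)$ is an integer. Then \eqref{eq:tilt} defines a new chart, in which $\tilde\theta$ and $\tilde\phi_1$ have periods $m_1$ and $\eps m_0/c$. In this chart $\tilde\vartheta=-\varpi_1$.

By Lemma \ref{lem:pattern}, choose a pattern $(\tilde a,\tilde b)$ for the new skeleton, supported in $\{k\neq0\}$ and close to that skeleton, with $\tilde ak\geq0$. Form the plug \eqref{eq:plug} in the new chart, with constants $\tilde\lambda,\tilde\delta$ and with $\tilde\chi\equiv1$. Insert it into $E_w$ using $j\circ g$ and a thin box. For small $\tilde\delta$ and $\eps$, conditions (M1) and (M2) hold. Condition (M3) holds because $h=0$ and $y_1=y_\Gamma$ imply $\tilde h=0$ and $\tilde y_1=y_\Gamma$. We obtain a model $Z'_\eps$.

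Write $r=\tilde h$, and let $\fh,\fe$ now denote the functions \eqref{eq:plug} of the new plug. Its parameterization identifies $Z_\eps'$ with $(E_w,\omega_\eps[\sigma'])$, where
\[
\sigma':=\sigma+d(g_*\alpha),\qquad \alpha:=-(\fh-r)\,\varpi_1+\fe\,dt.
\]
The form $\sigma'$ does not depend on $\eps$. The support of $g_*\alpha$ lies in any prescribed neighborhood of $X$ if $c$ is large, the pattern is close to the skeleton, and $\tilde\delta$ is small. The new trap and its chambers are unions of $\theta$-circles. Each new trap circle projects onto a $g$-circle in the support of $g_*\alpha$.

\begin{lem}\label{lem:newplug}
Given $c$ and the pattern, $\sigma'$ is admissible if $\tilde\lambda$ is small and then $\tilde\delta$ is small. The map $\Phi$ can be chosen to take $g$-circles to $g$-circles.
\end{lem}

\begin{proof}
Since $g$ preserves $\widehat\sigma$, it suffices to treat the path $u\alpha$, which is invariant under rotation of $\phi_1$. Use coordinates $(r,\tilde y_1,y',\phi,t)$ on $N$. All first derivatives of $\fh$ and $\fe$ other than $\partial_r$ are $O(\tilde\delta)$. Put $\fh_u':=1-u+u\,\partial_r\fh$. Then
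\begin{align*}
\widehat\sigma+u\,d\alpha={}&(d\tilde y_1-\fh_u'\,dr)\wedge\varpi_1+(u\,\partial_r\fe\,dr+c^{-1}k\,d\tilde y_1)\wedge dt\\
&+dy'\wedge\varpi'+c^{-1}d\tilde y_1\wedge(\partial_y\kappa\cdot dy)+O(\tilde\delta).
\end{align*}
The fourth term contains no angular differential. So the top power of this form is a fixed volume form times
\begin{equation}\label{eq:density}
cu\,\tilde\lambda\,\tilde a\,S_1'(r/\tilde\delta)+k\,\fh'_u+O(\tilde\delta).
\end{equation}
On the support of $\alpha$, $|k|$ is bounded below.

Where $|r|\geq3\tilde\delta$, we have $\fh_u'=1$. Choose $\tilde\lambda$ so that the first term of \eqref{eq:density} is at most $|k|/4$ in absolute value. Where $|r|\leq3\tilde\delta$, we have $S_1'=1$, so each of the first two terms is zero or has the sign of $k$. They do not vanish together, since $\fh_u'=0$ forces $u=1$ and $\tilde b=0$. By compactness, their sum is bounded away from $0$ independently of $\tilde\delta$. So \eqref{eq:density} is nonzero for small $\tilde\delta$.
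\end{proof}

\subsection{Proof of Proposition \ref{prop:renew}(a,d)}

\begin{proof}
By Lemmas \ref{lem:realize} and \ref{lem:newplug}, the models $Z_\eps'$ approximate $Z$.

For (a), take $\Delta=\id$. The preimage under $F_\eps$ of the new trap lies as close as we like to the compact, nowhere dense set $\bS^1\times\Psi(X)$. So it can be made to miss a point of $U$.

For (d), let $V_i\subseteq B_i$ be the non-empty open set of points whose trap circle meets $U$. Cover the new skeleton by finitely many smooth arcs, and cover the $\phi'$-torus by finitely many cubes. Place each product of an arc and a cube at $\eta=0$ and at its own constant value of $\phi_1$, and apply $g$. This gives disjoint $\widehat\sigma$-isotropic cells that together meet every $g$-circle in $X$. By Lemma \ref{lem:cells}, choose $\Delta$ so that $\Delta\Psi$ takes these cells into $V_0\cup V_1\cup V_2$.

Let $V'\subset V_0\cup V_1\cup V_2$ be a compact neighborhood of their images. Every $g$-circle in a small neighborhood of $X$ is taken by $\Delta\Psi$ to a curve that meets $\Int V'$. Build the new plug inside this neighborhood. Then, for small $\eps$, the preimage under $F_\eps$ of each new trap circle meets $\bS^1\times V'$. This is a compact subset of $\cO(U)$. Since $F_\eps^*\omega_\eps[\sigma']\to\omega_Z$, every leaf of $F_\eps^*\omega_\eps[\sigma']$ that passes through it meets $U$ when $\eps$ is small.
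\end{proof}

\subsection{Modifications along a strip}\label{subsec:strip}

Let $\sigma'$ be admissible. The restriction of $\sigma'$ to each level of $\eta$ has one-dimensional kernel. We call its integral curves \emph{trajectories}. They are the projections of the leaves of $\omega_\eps[\sigma']$. For a vector $v$ tangent to a trajectory, define $\beta(v)$ by
\[
\iota_v\widehat\sigma'=-\beta(v)\,d\eta.
\]
The integral of $\beta$ along an arc of a trajectory is its \emph{duration}. The form $\beta$ does not vanish on $N_k$. Away from the support of $\sigma'-\sigma$, we have $\beta=d\kappa=k\,dt$ on trajectories.

A \emph{strip} is an embedded rectangle in a level $\{\eta=\eta_0\}$ that is a union of trajectory arcs $I_x$, $x\in[0,1]$. Let $q(x)\in I_x$ be a smooth section.

\begin{lem}\label{lem:strip}
Near a strip there are coordinates $(\eta,z,\xi)$, where $z=(x,x^*,\zeta)\in\bR\times\bR\times\bR^{2n-6}$, in which the trajectories are the $\xi$-lines, $I_x$ lies over $z=(x,0,0)$, and
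\[
\widehat\sigma'=\omega_z+d\eta\wedge d\tau.
\]
Here $\omega_z$ is the standard symplectic form in $z$, and $\tau$ is a function that vanishes along $q$.

Let $J(\eta,z)$ and $\chi(\xi)$ be compactly supported, and set $\sigma'':=\sigma'+dJ\wedge d\chi$. Then there is an isomorphism from $\omega_\eps[\sigma'']$ to $\omega_\eps[\sigma']$, supported over this coordinate neighborhood, that covers the map
\[
(\eta,z,\xi)\mapsto\big(\eta,\ \varphi_{J(\eta,-)}^{\chi(\xi)}(z),\ \xi\big),
\]
where $\varphi$ denotes the Hamiltonian flow.
\end{lem}

\begin{proof}
Choose a hypersurface containing $q$ and transverse to the trajectories. Its slice at $\eta=\eta_0$ is symplectic. Take Darboux coordinates $z$ on this slice along the arc $q$. The kernel of $\widehat\sigma'$ on the hypersurface is transverse to the levels of $\eta$. Extend $z$ to be constant first along this kernel and then along trajectories.

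Now $\widehat\sigma'-\omega_z$ is closed and vanishes on each level of $\eta$, so it equals $d\eta\wedge d\tau$ for some $\tau$. It also vanishes on the hypersurface. After subtracting a function of $\eta$, we have $\tau=0$ there.

After adding a function of $(\eta,z,\xi)$ to $\theta$, we have $\omega_\eps[\sigma']=\eps\,d\eta\wedge d\theta+\omega_z$. This is a symplectic form in the variables $(\theta,\eta,z)$. On each slice $\{\xi=\mathrm{const}\}$, apply the time-$\chi(\xi)$ flow of $J$ with respect to this form. The resulting map pulls $\omega_\eps[\sigma']$ back to $\omega_\eps[\sigma']+dJ\wedge d\chi$.
\end{proof}

Note that $d\tau=\beta$ on trajectories. The top power of $\widehat\sigma'+u\,dJ\wedge d\chi$ is a fixed volume form times
\begin{equation}\label{eq:mod}
\partial_\xi\tau+u\,\chi'(\xi)\big(\partial_\eta J-d\tau(X_J)\big),
\end{equation}
where $X_J$ is the Hamiltonian vector field of $J(\eta,-)$ in the variable $z$. So $\sigma''$ is admissible if $J\,d\chi$ is supported in $N_k$ and \eqref{eq:mod} is nonzero there for all $u\in[0,1]$.

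\subsection{Proof of Proposition \ref{prop:renew}(b,c)}

\begin{proof}
Let $i=0$ in case (b). In case (c) we treat $i=1$; the proof for $i=2$ is the same with the directions of $y_1$ and $t$ reversed. Let $t_0$ be the height of the arm of $C_i$, let $\varsigma=\pm1$ be the sign of $a$ on $C_i$, and let $y_0:=-\frac52$. There are $5$ steps.

\noindent\textbf{Step 1:} We choose the constants. Start with any clock $k^0$, with primitive $\kappa^0$, and set $T:=2\sup|\kappa^0|+2$. Fix a small $d>0$ such that $k^0\neq0$ on all translates of the arm of $C_i$ by at most $d$ in the $t$-direction. Let $k:=m(y_1)k^0$, where $m\geq1$ and $m=1$ for $|y_1-y_0|\geq\frac15$. Take $m$ so large that
\begin{equation}\label{eq:long}
\int_{t_0-d}^{t_0}|k|\,dt>4T\qquad\text{for }|y_1-y_0|\leq\tfrac1{10},\ y'=0.
\end{equation}
Construct $\sigma'$ as in \S\ref{subsec:newplug} with the clock $k$ and with $cm_1>4T$.

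We work in the level $\eta=\eta_0$ on which $\tilde y_1=y_0$. By \eqref{eq:tilt}, the new plug meets this level only where $|y_1-y_0|<4\tilde\delta$. There the trajectories preserve $\fh$. They are directed by a vector field $v$ with $dt(v)=\partial_r\fh$ and $\varpi_1(v)=\partial_r\fe$, and $\beta(v)$ is given by \eqref{eq:density} with $u=1$. The proof of Lemma \ref{lem:newplug} therefore gives, for small $\tilde\delta$,
\begin{equation}\label{eq:speed}
\varsigma\beta(v)>0,\qquad \varsigma\beta(v)\geq\tfrac12|k|\,dt(v)
\end{equation}
when $y'=0$ and $|t-t_0|\leq d$. The trajectories through $\{t=t_0,\ y'=0,\ |r|\leq\tilde\delta\}$ are $\phi_1$-circles of duration $\varsigma cm_1$. The one with $r=0$ lies under the new chamber $K_i'$. On the trajectories with $\fh\neq0$, the coordinate $t$ is strictly increasing.

\noindent\textbf{Step 2:} We lay out the detour. Choose a smooth path $(y_1(x),t(x))$, $x\in[0,1]$, in the lift of $C_i$ to $\bR^2$. It starts at $(y_0,t_0)$, moves to the right along the arm, and is allowed to pause at corners.
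\begin{itemize}
\item If $i=1$, the path follows $C_1$ up the segment $\{y_1=-2\}$ and ends at $(-\frac9{10},\frac78)$.
\item If $i=0$, it reaches $(0,0)$, climbs the sine curve to $(0,L)$, and follows the arm to $(y_*,L)$. The integer $L$ is chosen below.
\end{itemize}
Let $p(x)$ be the point with $\eta=\eta_0$, $y=(y_1(x),0)$, $\phi=(\phi_1(x),0)$ and $t=t_0$. Here $\phi_1(x)=0$ until the path reaches $y_1=y_0+\frac15$. After that, $\phi_1(x)$ has positive derivative and stays very small. Let $q(x)$ be the point at height $t(x)$ on the trajectory through $p(x)$. Thus $q(x)=p(x)$ until the path first leaves the arm. The duration from $p(x)$ to $q(x)$ is either $0$ or a difference of two values of $\kappa^0$. Its absolute value is at most $T-2$.

If $i=1$, the trajectory from $p(1)$ to $q(1)$ contains a point $x_*\in N_k$ lying over $C_0$.

If $i=0$, the trajectories may leave $N$, and we follow them in the chart itself rather than through $j$. This is legitimate for the following reason. For small $\eps$, their $\theta$-circles lie close to $\cA$. By \eqref{eq:avoid}, they avoid the part of the new plug that is moved by $g$. The rest of the new plug lies where $j=\id$, and it meets the level $\eta_0$ only near $y_1=y_0$. So near these trajectories we still have $\omega_\eps[\sigma']=\eps\,d\eta\wedge\vartheta+\sigma'$, with $\sigma'=\sigma$ away from $y_1=y_0$. The function $\kappa$ is defined for all $(y,t)$. Hence \S\ref{subsec:strip} applies, provided that each form $J\,d\chi$ we use is supported in the part of $N_k$ where $j=\id$.

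Since $w$ is irrational, (P3) lets us choose $L$ with two properties. First, $L\nu$ is very close to $0$ in the $\phi$-torus. By (P1), the curves $p$ and $q$ then lie in the part of $N_k$ where $j=\id$. Second, the trajectory from $p(1)$ to $q(1)$ contains a point $x_*$ whose $\theta$-circle meets $U\setminus j(Q)$ for all small $\eps$. Both conditions are open, so we may choose $L$ before $\phi_1(x)$. Take the range of $\phi_1(x)$ so small that it is disjoint from its translates by $l\nu_1$ for $1\leq l\leq L+2$.

In both cases, consider the trajectories through those $p(x)$ that lie outside the new plug. Follow them from height $t_0-\frac45$ (if $i=0$) or $-\frac1{20}$ (if $i=1$) to slightly beyond $q(x)$. By our choices, they form an embedded strip.

\noindent\textbf{Step 3:} We arrange the following.
\begin{itemize}
\item[$(*)$] For each $x$, the backward trajectory of $p(x)$ accumulates duration $2T$ in absolute value before it leaves $\{t_0-d\leq t\leq t_0\}$.
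\end{itemize}
By \eqref{eq:long} and \eqref{eq:speed}, this already holds when $y_1(x)\leq y_0+\frac1{10}$. For the other values of $x$, we borrow duration from an arm of the opposite sign.

Apply Lemma \ref{lem:strip} to the part of the strip where $y_1(x)\geq y_0+\frac1{20}$, with $\xi=t$ and $J=\rho(\eta)A(z)$. Here $A\geq0$, $\rho(\eta_0)=0$ and $\rho'(\eta_0)=1$. Let $\chi'$ consist of two short bumps. One has sign $\varsigma$ and is supported in $(t_0-d,t_0)$. The other has sign $-\varsigma$ and is supported near an earlier height $t_1$ at which the trajectories over $\supp A$ cross an arm of the opposite sign. Then $\chi'$ and $\partial_\xi\tau$ have the same sign on the support of $J\,d\chi$.

For given $A$ and $\chi$, we can choose $\rho$ so that $|\rho|$ and the negative part of $\rho'$ are arbitrarily small. Then \eqref{eq:mod} is nonzero, and the new form is admissible. On the level $\eta_0$, the trajectories do not change, while $\beta$ changes by $A\,d\chi$.

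If $i=1$, make one such modification, with $t_1=0$. If $i=0$, make two in succession. The first has $t_1=-\frac34$, and $A$ is supported where $y_1<\frac12$. The second has $t_1=-\frac14$, and $A$ is supported where $y_1>-\frac12$. The forms $J\,d\chi$ are supported where $j=\id$, by (M2) and (P1). Taking the functions $A$ large enough gives $(*)$. The durations from $p(x)$ to $q(x)$ are unchanged. We continue to write $\sigma'$ for the modified form.

\noindent\textbf{Step 4:} We make the detour. On each trajectory, let $\tau$ be the duration measured from $q(x)$. By Step 2 and $(*)$, the backward trajectory of $p(x)$ contains an arc in $\{t_0-d\leq t\leq t_0\}$ on which $\varsigma\tau$ runs through $[-T-1,-T]$. Let $I_x$ begin with this arc and end just after $q(x)$, with an arc on which $\varsigma\tau$ runs through a short fixed interval $[0,\tau_0]$. Both end arcs lie in the part of $N_k$ where $j=\id$.

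The arcs $I_x$ form a strip. Outside the new plug this follows from Step 2. Inside it, distinct arcs either have distinct values of $\fh$ or lie on distinct $\phi_1$-circles. The latter arcs do not close up, because $cm_1>4T$.

Apply Lemma \ref{lem:strip} to this strip and the section $q$. Choose $\xi$ so that $\xi-\varsigma\tau$ is constant near each of the two families of end arcs. Let $\chi(\xi)$ rise from $0$ to $1$ within the first family and return to $0$ within the second. Let
\[
J=\pm\,x^*\,\chi_1(x^*/\delta_1)\,\chi_2(\eta,x,\zeta),
\]
where $\chi_1$ is a cutoff equal to $1$ near $0$, and $\chi_2$ is a cutoff equal to $1$ near $\{\eta_0\}\times[0,1]\times\{0\}$. Choose the sign so that the time-one flow of $J(\eta_0,-)$ takes $(1,0,0)$ to $(0,0,0)$.

On the support of $\chi'$ we have $d\tau(X_J)=0$ and $\partial_\xi\tau=\varsigma$. Also, $\partial_\eta J=O(\delta_1)$. By \eqref{eq:mod}, the form $\sigma'':=\sigma'+dJ\wedge d\chi$ is admissible for small $\delta_1$.

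\noindent\textbf{Step 5:} Compose the isomorphisms of Lemma \ref{lem:strip} from Steps 3 and 4. They identify $(E_w,\omega_\eps[\sigma''])$ with the model $Z'_\eps$. Since $\chi=1$ at $x_*\in I_1$, they take $\bS^1\times\{x_*\}$ to a $\theta$-circle over $I_0$. Therefore $\bS^1\times\{x_*\}$ lies in the chamber $K_i'$. Apply Lemma \ref{lem:realize} to $\sigma''$.

In case (b), this circle meets $U\setminus j(Q)$, where $F_\eps$ is the identity. So $K_0'$ meets $F_\eps(U)$.

In case (c), $\Psi\Phi(x_*)$ lies in $B_0$. For each $l$, choose also a point $x_l\in N_k$ over $\widetilde C_l$, outside the regions modified in Steps 3 and 4, such that $\bS^1\times\{x_l\}\subset K_l'$. Then $\Psi\Phi(x_l)\in B_l$. By Lemma \ref{lem:cells}, choose $\Delta$ so that $U$ meets the trap circle over $\Delta\Psi\Phi(x_*)$, and also the trap circle over $\Delta\Psi\Phi(x_l)$ whenever $K_l$ meets $U$. For small $\eps$, the chamber $K_i'$ and all these chambers $K_l'$ meet $F_\eps(U)$.
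\end{proof}

\appendix

\section{Existence of patterns}\label{sec:patterns}

\begin{proof}[Proof of Lemma \ref{lem:pattern}]
The only issue is the balancing condition (iii). We obtain it by adding mirror copies and using inclusion--exclusion.

All cutoff functions below take values in $[0,1]$ and satisfy (iv). Such functions are obtained by composing any smooth function with a step function that vanishes for $u\leq0$, equals $e^{-1/u}$ for small $u>0$, and equals $1$ for $u\geq1$. For a cutoff $\beta(y)$, define the \emph{truncation}
\[
(a,b)_\beta:=\big((1-\beta)a,\ 1-(1-\beta)(1-b)\big).
\]
Truncation preserves (iii), (iv), and the property that $a\neq0$ wherever $b=0$. It changes nothing where $\beta=0$, and gives $(0,1)$ where $\beta=1$. We may thus ignore the variable $y'$, and truncate at the end by a cutoff in $y'$ that vanishes near $0$.

Each $t$-circle over $[y_-,y_+]$ meets both $O^+$ and $O^-$ in points off the skeleton. Cover $[y_-,y_+]$ by finitely many short open intervals $I_l$, with only consecutive ones overlapping. If they are short enough, then over each $\overline I_l$ we can find as many thin horizontal rectangles as we need in each of $O^+$ and $O^-$. We choose all these rectangles disjoint from each other and from the skeleton, and call them \emph{slots}. Choose cutoffs $\beta_l$, with $1-\beta_l$ supported in $I_l$, such that near $[y_-,y_+]$ at least one $\beta_l$ vanishes at each point.

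Let $b_+$ vanish near $C_0$ and equal $1$ outside a very small neighborhood of $C_0$. Put $a_+:=1-b_+$. Fix $y$ and $F$, and write $M(a,b):=\int aF(b)\,dt$. Where $a_+(y,-)$ is not identically zero, at most two of the $\beta_l(y)$ differ from $1$, and one of them is $0$. Therefore
\begin{equation}\label{eq:ie}
M(a_+,b_+)-\sum_lM\big((a_+,b_+)_{\beta_l}\big)+\sum_lM\big(((a_+,b_+)_{\beta_l})_{\beta_{l+1}}\big)=0.
\end{equation}

Each truncated pair in \eqref{eq:ie} is supported over some $I_l$, and equals $(0,1)$ near the height of any slot over $I_l$. Cut the $t$-circle at that height and compress the pair affinely into an unused slot. Divide $a$ by the height of the slot, so that $M$ is unchanged. For the pairs in the first sum, reverse the sign of $a$ and use slots in $O^-$. For those in the second sum, use slots in $O^+$.

Repeat this for $C_1\cup C_2$, with the signs exchanged. All the resulting pieces have disjoint supports. Together they define a pair $(a,b)$ satisfying (i), (ii) and (iv), with the required supports and signs. Property (iii) follows from \eqref{eq:ie}.
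\end{proof}

\end{document}
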